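\documentclass[11pt,a4paper]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\e}{\varepsilon}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\fm}{\mathfrak m}
\newcommand{\bw}{\mathbf w}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\title[A criterion for absolutely continuous invariant measures]
{A necessary and sufficient condition for absolutely continuous invariant measures of quadratic and long-branched unimodal maps}
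\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which real quadratic polynomials have an absolutely continuous invariant probability measure. For a nonrenormalizable $S$-unimodal map with a recurrent critical point of order at most two, such a measure exists if and only if an explicit series, with one term for each cascade of central returns, converges. The same criterion holds for long-branched maps of every critical order. It follows that a nonrenormalizable quadratic map has such a measure if the derivatives along its critical orbit have lower limit greater than $4$ in absolute value, or if its $k$-th cascade has length $o(k^2)$. Both thresholds are optimal.
\end{abstract}

\maketitle

\section{Introduction}

A basic problem of one-dimensional dynamics is to decide, from the behavior of the critical point $c$, whether a unimodal map $f$ has an absolutely continuous invariant probability measure (an \emph{acip}). In the real quadratic family this happens for a set of parameters of positive measure \cite{Ja}, and in fact for almost every parameter without an attracting cycle \cite{Ly02}. These theorems do not tell whether a given map has an acip.

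Sufficient conditions have been weakened in several steps. Misiurewicz \cite{Mi} assumed that $c$ is not recurrent, and Collet and Eckmann \cite{CE} that $|Df^n(f(c))|$ grows exponentially. Nowicki and van Strien \cite{NS} needed only a summability condition on these derivatives. Bruin, Shen, and van Strien \cite{BSS} needed only that they eventually exceed a large constant; see also \cite{BRSS}. Parallel conditions on the scaling factors of the principal nest were given by Martens and Nowicki \cite{MN} and in \cite{BSS}.

In the opposite direction, two mechanisms are known to destroy the acip of a nonrenormalizable quadratic map. The first is the almost restrictive interval of Johnson \cite{Jo}, used also by Hofbauer and Keller \cite{HK}. The second is the almost saddle-node bifurcation of Bruin \cite{Br94}. Both produce long cascades of central returns, and Martens and Nowicki showed that a quadratic map with recurrent critical point and finitely many central returns has an acip. It has remained to understand how long the cascades may be, and how their effects add up. The answer cannot be purely combinatorial, since the existence of an acip is not a topological invariant \cite{Br98}. The known general characterizations, by the Lyapunov exponent of a typical point \cite{Ke} and by the integrability of an inducing time \cite{Br95a}, concern typical orbits and not the critical one.

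For long-branched maps, Bruin \cite{Br94} reduced the problem to the summability of the lengths of the central intervals of monotonicity. Bl\'e \cite{Ble} and Olivares-Vinales \cite{OV} studied the long-branched maps with Sturmian combinatorics. The paper \cite{OV}, which is our starting point, obtains an acip for critical order at most two when the $k$-th cascade has length at most about $\log k$. It also excludes an acip when a series over close returns of the critical point diverges. Here we show that a weighted series of this kind decides the problem for arbitrary combinatorics.

\subsection{Statement of the main results}

Throughout, $f$ is a nonrenormalizable $S$-unimodal map of critical order $\ell>1$, all of whose periodic orbits are repelling and whose critical point $c$ is recurrent. We write $c_n=f^n(c)$. Let $I_0\supset I_1\supset\cdots$ be the principal nest, and let $m(1)<m(2)<\cdots$ be the integers $m$ for which the return to $I_{m-1}$ is noncentral; see \S\ref{sec:prelim}. Put
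\[ U_k=I_{m(k)},\qquad V_k=I_{m(k)+1},\qquad L_k=m(k+1)-m(k),\qquad \e_k=|V_k|/|U_k|. \]
Let $p_k$ be the first return time of $c$ to $U_k$, and let $g_k=f^{p_k}\colon V_k\to U_k$ be the central branch. The number $L_k$ is the \emph{length} of the $k$-th cascade, which contains $L_k-1$ central returns. The cascade is \emph{high} (of Ulam--Neumann type) if $c\in g_k(V_k)$, and \emph{low} (of saddle-node type) otherwise. Our geometric hypothesis is
\begin{equation}\label{G}
 \sum_k\e_k^{1/\ell}<\infty. \tag{G}
\end{equation}
It places no restriction on the lengths $L_k$. It holds automatically when $\ell\le2$, by the decay of geometry \cite{Ly94,Sh}.

Define
\[ \Psi_k=\sum_{j\ge0}\ \sum_{x\in g_k^{-j}(c)}\frac1{|Dg_k^j(x)|},\qquad \Pi_k=\prod_{i<k}\Psi_i,\qquad
 W_k=\Pi_k\,(L_k+\Psi_k)\,p_k\,|c_{p_k}-c|. \]
Thus $\Psi_k=1$ for a low cascade, and $1<\Psi_k<\infty$ for a high one. Finally, put
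\[ \alpha_-=-2\ell,\qquad \alpha_+=(1-1/\ell)^{\ell-1}, \]
and let $\cK_\delta$ be the set of $k$ such that $L_k\ge2$ and $Df^{p_k}(c_1)$ is within $\delta$ of $\alpha_-$ or of $\alpha_+$.

\begin{theorem}\label{thm:main}
Suppose that $\ell\le2$, or more generally that \eqref{G} holds. The following statements are equivalent:
\begin{enumerate}[(1)]
\item $f$ has an absolutely continuous invariant probability measure.
\item $\sum_{k\,:\,L_k\ge2}W_k<\infty$.
\item $\sum_{k\in\cK_\delta}W_k<\infty$ for some $\delta>0$.
\end{enumerate}
\end{theorem}

This settles the question for every real quadratic polynomial. There is no acip if the polynomial has a nonrepelling cycle or is infinitely renormalizable \cite{MS}. Otherwise its last renormalization is covered either by \cite{Mi} or by Theorem~\ref{thm:main}. For large $\ell$ some hypothesis is needed, since the Fibonacci map has no central returns and no acip \cite{BKNS}.

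The product $\Pi_k$ is, up to bounded factors, the density of orbits that reach the critical point at the scale of $U_k$. A saddle-node cascade delays orbits without changing this density. An almost restrictive interval multiplies it by $\Psi_k$ at all smaller scales. The weights are universal: for $\ell\le2$ one may replace $\Psi_k$ by a fixed function of one ratio $T_k$, and this function is comparable to $((T_k+1)/(T_k-1))^{1/\ell}$; see Proposition~\ref{prop:universal}. For $x^2+a$ the ratio is $T_k=|c_{p_k}/\beta_k|$, where $\beta_k$ is the orientation-preserving fixed point of $g_k$.

Our second result identifies, for nonrenormalizable quadratic maps, the optimal constant in the theorem of Bruin, Shen, and van Strien. For $\ell=2$ we have $\alpha_-=-4$ and $\alpha_+=1/2$.

\begin{theorem}\label{thm:values}
Let $\ell\le2$. If $f$ has no acip, then the sequence $Df^{p_k}(c_1)$ accumulates at $\alpha_-$ or at $\alpha_+$. In particular, $f$ has an acip whenever
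\[ \liminf_{n\to\infty}|Df^n(c_1)|>2\ell. \]
There is a nonrenormalizable quadratic polynomial without an acip for which this lower limit equals $4$, and another for which $Df^{p_k}(c_1)\to1/2$.
\end{theorem}

The criterion also gives a sufficient condition that depends only on the combinatorics.

\begin{theorem}\label{thm:lengths}
Let $\ell\le2$. Suppose that $\sum_{j\le k}\log L_j=o(k^2)$, and that $L_k=o(k^2)$ along the high cascades. Then $f$ has an acip. In particular, it suffices that $L_k=o(k^2)$. For quadratic polynomials, neither of the two hypotheses can be weakened by replacing $o(k^2)$ with $O(k^2)$.
\end{theorem}

For long-branched maps, that is, maps with bounded kneading map, the weights disappear and the critical order plays no role.

\begin{theorem}\label{thm:long}
Let $f$ be long-branched, of any critical order $\ell>1$. Then $f$ has an acip if and only if
\[ \sum_{k\,:\,L_k\ge2}L_k\,p_k\,|c_{p_k}-c|<\infty. \]
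\end{theorem}

In particular, the obstruction found in \cite[Proposition~5.4]{OV} for Sturmian maps is the only one; see Example~\ref{ex:sturmian}.

\subsection{Organization}

Section~\ref{sec:prelim} fixes the notation and recalls the results that we use. In \S\ref{sec:cascade} we compare a single cascade with a map $x\mapsto|x|^\ell+v$. In \S\ref{sec:density} we introduce an induced Markov map and prove that the density of visits to the critical point at level $k$, during one inducing period, is comparable to $\Pi_k$. In \S\ref{sec:shrink} we bound the time for which an orbit can follow the critical orbit. Theorem~\ref{thm:main} is proved in \S\ref{sec:existence} and \S\ref{sec:nonexistence}, and the other three theorems in \S\ref{sec:applications}.

\section{Preliminaries}\label{sec:prelim}

We normalize the phase interval $I$ so that $|I|=1$ and $c=0$, and we write $x_t=f^t(x)$. The letter $C$ denotes constants that may depend on $f$ and $\delta$, but not on $k$. The symbols $O$ and $\asymp$ are used in the same way, and $o(1)$ refers to $k\to\infty$.

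\subsection{\texorpdfstring{$S$}{S}-unimodal maps}

An \emph{$S$-unimodal map} is a $C^1$ map $f\colon I\to I$, with $f(\partial I)\subset\partial I$, that has a single critical point $c$, an interior extremum, and is $C^3$ with negative Schwarzian derivative elsewhere. We require that $|\phi_1\circ f|=|\phi_0|^\ell$ near $c$, for $C^3$ diffeomorphisms with $\phi_0(c)=\phi_1(f(c))=0$. An interval around $c$ is \emph{symmetric} if its endpoints have the same image.

We use the following known facts about such maps when all periodic orbits are repelling.

\begin{theorem}\label{thm:known}
\begin{enumerate}[(a)]
\item \textup{(Contraction principle; see \cite{MS}.)} As a neighborhood $J$ of $c$ shrinks to $c$, the lengths of the components of $f^{-n}(J)$ tend to zero uniformly in $n$.
\item \textup{(\cite{Mi}; see \cite{MS}.)} Let $J$ be a neighborhood of $c$. Almost every orbit visits $J$ infinitely often. There is $C_J$ such that $\log|Df^n(x)|\ge n/C_J-C_J$ whenever $x_0,\dots,x_{n-1}\notin J$.
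\item \textup{(\cite[Lemma~1.1]{NP}, after \cite{DPU}.)} For every $x$ and $n$, the sum $\sum_{t=0}^n\log(1/|x_t|)$, with one largest term omitted, is at most $Cn$.
\item \textup{(\cite{Ke}.)} If $\limsup_n\frac1n\log|Df^n(x)|>0$ on a set of positive Lebesgue measure, then $f$ has an acip.
\item \textup{(\cite{BL,Ke,Le}; see also \cite{Do}.)} An acip is ergodic and has positive Lyapunov exponent. For almost every point $(y_n)_{n\in\mathbb Z}$ of its natural extension, some neighborhood of $y_0$ pulls back diffeomorphically along the whole backward orbit.
\end{enumerate}
\end{theorem}

Item (c) and nonflatness give
\begin{equation}\label{eq:NP}
 \log\frac1{|c_n|}\le Cn,\qquad \log|Df^n(x)|\ge-Cn-C\max_{t<n}\log\frac1{|x_t|}.
\end{equation}

\subsection{Distortion}

For an open interval $J$, let $\cC(J)$ be the set of finite or countable sums $\varphi=\sum|\psi'|$, where each $\psi\colon J\to I$ is a diffeomorphic inverse branch of an iterate of $f$. The identity is allowed. Each function $|\psi'|^{-1/2}$ is concave, because $\psi$ has nonnegative Schwarzian derivative. This gives the following form of the Koebe principle: for $\varphi\in\cC(J)$ and $x,y\in J$,
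\begin{equation}\label{K1}
 \varphi(x)\le\Bigl(1+\frac{|x-y|}{\dist(x,\partial J)}\Bigr)^2\varphi(y).
\end{equation}
If $J$ is small and symmetric, concavity also gives
\begin{equation}\label{K2}
 \varphi(x)\le5\varphi(y)\qquad\text{whenever $x$ lies between $0$ and $y$.}
\end{equation}
Consequently, for symmetric intervals $J''\subset J'\subset J$,
\begin{equation}\label{K3}
 \varphi(0)\le\frac C{|J'|}\int_{J'}\varphi,\qquad \int_{J''}\varphi\le C\frac{|J''|}{|J'|}\int_{J'}\varphi,\qquad
 \int_J\varphi(y)\log\frac1{|y|}\,dy\le C\log\frac1{|J|}\int_J\varphi.
\end{equation}

Let $\eta\le1$. An interval $J'$ is \emph{$\eta$-deep} in $J$ if both components of $J\setminus J'$ have length at least $|J'|/\eta$. In that case \eqref{K1} shows that $\int_{J'}\varphi$ is at most $9\eta$ times the integral of $\varphi$ over either component. So, for small $\eta$, a diffeomorphic pullback of the pair is $9\eta$-deep. Nonflatness gives
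\begin{equation}\label{eq:fold}
 |J'|/|J|\le C\bigl(|f(J')|/|f(J)|\bigr)^{1/\ell}\qquad\text{for intervals }J'\subset J.
\end{equation}
Hence one pullback through the critical point turns an $\eta$-deep pair into a $C\eta^{1/\ell}$-deep pair.

\subsection{The principal nest}

Let $I_0$ be the open symmetric interval that has the orientation-reversing fixed point as an endpoint. Let $\cR_n$ be the first return map to $I_n$, and let $I_{n+1}$ be the component of its domain that contains $c$. The intervals $I_n$ are symmetric and shrink to $c$. They are \emph{nice}: the orbit of $\partial I_n$ never enters $I_n$. The return to $I_n$ is \emph{central} if $\cR_n(c)\in I_{n+1}$.

\begin{theorem}[\cite{Sh}; see \cite{Ly94} for $\ell=2$]\label{thm:decay}
If $1<\ell\le2$, then $\e_k$ tends to zero at least exponentially fast.
\end{theorem}

When $k$ is fixed we omit it from the notation, and we write $m=m(k)$, $U'=U_{k+1}$ and $V'=V_{k+1}$. Then $I_{m+j}=g^{-j}(U)$ for $0\le j\le L$, and $c_p\in I_{m+L-1}\setminus U'$. In particular $g^{-1}(U')\subset U'$. Moreover,
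\begin{equation}\label{eq:exit}
 y\in U',\ g(y)\notin U'\quad\Longrightarrow\quad g^i(y)\in I_{m+L-i}\setminus I_{m+L-i+1}\quad(1\le i\le L).
\end{equation}
Every return to $U_k\subset V_{k-1}$ takes time at least $p_{k-1}$. Applying \eqref{eq:exit} to $y=c$, we get
\begin{equation}\label{eq:pk}
 p_{k+1}\ge L_kp_k+p_{k-1}.
\end{equation}

In a high cascade, $g$ has two inverse branches $\psi_\pm\colon U'\to U'$. For a word $\bw=w_1\cdots w_n$ in the letters $\pm$, put $\psi_\bw=\psi_{w_1}\circ\dots\circ\psi_{w_n}$. For $\varphi\ge0$ on $U'$, put
\[ \cL\varphi=\sum_\pm|\psi_\pm'|\,\varphi\circ\psi_\pm,\qquad G\varphi=\sum_{j\ge0}\cL^j\varphi. \]
In a low cascade $g^{-1}(U')$ is empty, and we put $\cL=0$ and $G\varphi=\varphi$. In both cases $G$ preserves $\cC(U')$, and $\Psi=G1(0)$.

The \emph{hole} $H=H_k$ is the component of $U'\setminus g^{-1}(U')$ that contains $c$. An orbit of $g$ leaves $U'$ at most once. Together with \eqref{K3}, this gives
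\begin{equation}\label{eq:flux}
 \int_{U'\setminus g^{-1}(U')}G\varphi\le\int_{U'}\varphi,\qquad G\varphi(0)\le\frac C{|H|}\int_{U'}\varphi,\qquad \Psi|H|\le C|U'|
\end{equation}
for $\varphi\in\cC(U')$. The first inequality and \eqref{K1} show that every $\Psi_k$ is finite.

Omitting finitely many cascades therefore changes $\Pi_k$ only by a constant factor. \emph{From now on we number the cascades starting from a sufficiently deep one, which receives the index $0$.} The constants in \S\ref{sec:cascade} and \S\ref{sec:density} do not depend on this choice. Later ones may.

\subsection{Pieces and pullbacks}

A \emph{piece} of \emph{depth} $d(P)=n$ is a component $P$ of $f^{-n}(U_0)$. The depth is well defined because the endpoints of $U_0$ are not periodic. Since $U_0$ is nice, if two pieces meet then the deeper one is contained in the other. A piece is \emph{critical} if it contains $c$. Critical pieces are symmetric. The intervals $I_{m+j}$, $0\le j\le L$, are critical pieces of depth $d_k+jp_k$, where $d_k=\sum_{0\le i<k}L_ip_i$. By \eqref{eq:pk} we have $L_ip_i\le p_{i+1}$ and $p_{i+2}\ge2p_i$. Hence
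\begin{equation}\label{eq:depth}
 d_k\le4p_k,\qquad \tfrac54d_k\le d_{k+1}\le5L_kp_k.
\end{equation}

Suppose that $x_t\in P$ and $0\le s\le t$. The \emph{pullback} of $P$ to time $s$ is the piece of depth $d(P)+t-s$ that contains $x_s$. We call $t$ a \emph{$P$-time} of $x$ if no pullback to a time $s<t$ is critical. Equivalently, $f^t$ maps a neighborhood of $x$ diffeomorphically onto $P$. Such a $t$ is also a $P'$-time for every piece $P'\subset P$ containing $x_t$.

A visit $x_t\in U$ is called \emph{fresh} unless $t\ge p$ and $x_{t-p}\in V$, that is, unless the previous visit to $U$ was in $V$.

\begin{lemma}\label{lem:rules}
Let $Y$ be a critical piece and let $P$ be a piece.
\begin{enumerate}[(a)]
\item A critical pullback of $Y$ to an earlier time lies in $Y$, and lies in $I_{n+1}$ if $Y=I_n$. In particular, the first visit to $Y$ is a $Y$-time.
\item If $s$ is a $Y$-time of $x$ and $t\ge1$ is a $P$-time of $x_s$, then $s+t$ is a $P$-time of $x$.
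\item If $x_s\in Y$ and $t>s$ is a $P$-time of $x$, then $t+d(P)>s+d(Y)$.
\item A critical pullback of $U$ from a fresh visit to an earlier time lies in $H$.
\item If $U'\subset Y\subset U$ and $t$ is a $Y$-time that is not fresh, then $c_p\notin Y$ and $x_{t-p}\in U'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Items (a)--(c) follow from nestedness. For (b), note that a noncritical piece meeting $Y$ lies in $Y$.

For (d), let $Z$ be a critical pullback from time $t$ to time $s$, so that $c_{t-s}\in U$. If $t-s\le Lp$, then $t-s=jp$ and $Z=I_{m+j}$ for some $j\geq1$, and the visit is not fresh. Hence $t-s>Lp$ and $Z\subset U'$. The interval $g^L(Z)$ lies in the return domain to $U$ that contains $g^L(c)$, so it misses $V$. Since $g^{L-1}(U')\subset V$, the interval $g(Z)$ misses $U'$. Thus $Z\subset H$.

For (e), if $c_p\in Y$ then the pullback to time $t-p$ is the critical piece $g^{-1}(Y)$. So $c_p\notin Y$. It follows that $Y\subset I_{m+L-1}$ and $x_{t-p}\in U'$.
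\end{proof}

\section{The geometry of a central cascade}\label{sec:cascade}

We assume \eqref{G} until the end of \S\ref{sec:nonexistence}. In this section we fix $k$ and put $\eta=\e_{k-1}$.

\subsection{The polynomial model}

The central branch is close to a power map, as in \cite{Ly94,MN}. Indeed, since $g_{k-1}^{-1}(U_k)\subset U_k$, the first return of $c$ to $U_k$ is a fresh visit to $U_{k-1}$. By Lemma~\ref{lem:rules}(d), $f^{p-1}$ maps a neighborhood of $f(V)$ diffeomorphically onto $U_{k-1}$. So the iterates $f^n$ with $n<p$ have distortion $1+O(\eta)$ on $f(V)$.

Let $X$ be a suitable constant multiple of $\phi_0$. This coordinate has distortion $1+O(\eta)$ on $U$. In it, $I_{m+j}=(-u_j,u_j)$, the map $g$ is even, and
\begin{equation}\label{eq:model}
 g(X)=v+(1+O(\eta))X^\ell,\qquad g'(X)=(1+O(\eta))\,\ell X^{\ell-1}\qquad(0\le X\le u_1).
\end{equation}
The cascade is high if $v<0$ and low if $v>0$. With $r=|v|$, we have $g(u_j)=u_{j-1}$ for $1\le j\le L$, and $u_L<r<u_{L-1}$. The chain rule gives
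\begin{equation}\label{eq:derivative}
 Df^p(c_1)=(1+O(\eta))\,\ell\,\sgn(v)\,r^{\ell-1}.
\end{equation}
In a high cascade we let $\psi_+$ be the branch on which $X>0$.

\begin{lemma}\label{lem:high}
There are constants $\lambda,\Lambda>1$ with the following property. In a high cascade, $g$ has a unique fixed point $\beta>0$, and $\beta<u_L$. Put $T=r/\beta$ and $\gamma=((T-1)/(T+1))^{1/\ell}$. Then:
\begin{enumerate}[(a)]
\item $g'\ge2$ on $[\beta,u_1]$, and $r^{\ell-1}=(1+O(\eta))T^{\ell-1}(T+1)$.
\item $u_L-\beta\ge\Lambda^{-L}u_L$.
\item If $\bw$ has length $n$, then $|\psi_\bw(U')|\le C\lambda^{-n}|U'|$. Moreover, $\psi_\bw(U')$ is $C\Lambda^L\lambda^{-n}$-deep in $U'$ whenever this number is at most $1$.
\item $\Psi\asymp1/\gamma$, and $\Psi=\gamma^{-1}(1+O(\gamma+\eta))$. In particular $\Psi\le C\Lambda^L$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $g(u_L)>r$, there is $X_*\in(0,u_L)$ with $g(X_*)=r>X_*$. It satisfies $X_*^\ell=(2+O(\eta))r$. Let $\beta<X_*$ be the smallest positive fixed point. Then $\beta^\ell=(1+O(\eta))(r+\beta)$, that is, $\beta^{\ell-1}=(1+O(\eta))(T+1)$. This proves (a) and the uniqueness of $\beta$. In particular $r^{\ell-1}\ge2-O(\eta)$.

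(b) If $r$ exceeds a suitable constant, then $\beta/r$ is small and $(u_L/\beta)^\ell\ge3/2$. Otherwise $u_L$ and $\beta$ are bounded, and $g'\le C$ to the left of $\beta+1$. We have $u_0\asymp u_1/\e_k\to\infty$, so the orbit of $u_L$ passes $\beta+1$ within $L$ steps. Thus $C^L(u_L-\beta)\ge1$.

(c) We adapt the classical invariant metric of the Chebyshev map. Put $\omega(X)=(r^2-X^2)^{1-1/\ell}$. For $0<|X|<X_*$ and $\sigma=|X|/r$, formula \eqref{eq:model} and the inequality $X_*<r$ give
\[ r+g(X)=(1+o(1))|X|^\ell,\qquad r-g(X)\le(2+o(1))\,r\,(1-\sigma^\ell). \]
Since $(1-\sigma^2)/(1-\sigma^\ell)\ge\min\{1,2/\ell\}$, we obtain
\[ \frac{|g'(X)|\,\omega(X)}{\omega(g(X))}\ge(1-o(1))\,\ell\Bigl(\frac r{\max\{2,\ell\}}\Bigr)^{1-1/\ell}
 \ge(1-o(1))\,\frac{\ell\,2^{1/\ell}}{\max\{2,\ell\}^{1-1/\ell}}. \]
The last fraction equals $\ell\,2^{2/\ell-1}$ for $\ell\le2$ and $(2\ell)^{1/\ell}$ for $\ell\ge2$. So the left side exceeds some $\lambda>1$. It follows that $|\psi_\bw'(X)|\le\lambda^{-n}(1-X^2/u_L^2)^{1/\ell-1}$ on $U'$, and integration gives the bound on the length. The interval $\psi_\bw(U')$ meets $[-\beta,\beta]$, so the second claim follows from (b).

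(d) On the set $\{g\le0\}$ we have $|X|\le(2^{-1/\ell}+o(1))u_L$. By \eqref{K1},
\begin{equation}\label{eq:middle}
 \varphi\asymp\varphi(0)\ \text{ on }\{g\le0\},\qquad\text{for all }\varphi\in\cC(U').
\end{equation}
Write $\{g\le-\beta\}=[-h,h]$. Then $h/\beta=(1+O(\eta))\gamma$. By Theorem~\ref{thm:known}(b), the intervals $\psi_\bw([-h,h])$ tile $[-\beta,\beta]$ up to a null set. Thus the mean of $G1$ over $[-h,h]$ is $(1+O(\eta))/\gamma$. On this interval $G1\asymp\Psi$ by \eqref{eq:middle}, and $G1=(1+O(\gamma))\Psi$ by \eqref{K1}. The last claim follows from (b), since $r>u_L$.
\end{proof}

\begin{lemma}\label{lem:sizes}
\begin{enumerate}[(a)]
\item If $L\ge2$, then $|I_{m+j}|\le C\max\{2^{-j}|V|,|c_p|\}$ for $1\le j\le L$. Also $|U'|\le C|c_p|$ and $\Psi|c_p|\le C(|c_p|+\Psi|U'|)$.
\item Given $\delta>0$, there is $\theta<1$ such that every sufficiently deep cascade with $k\notin\cK_\delta$ satisfies $\Psi\le C$ and $|I_{m+j}|\le C\theta^j|V|$ for $1\le j\le L$.
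\end{enumerate}
\end{lemma}

\begin{proof}
Put $v_+=\max_{X\ge0}(X-X^\ell)$, so that $\ell v_+^{\ell-1}=\alpha_+$. Consider a low cascade with $L\ge2$. Then $u_0\le u_1+2u_1^\ell$ and $u_0/u_1\to\infty$, so $u_1\to\infty$. The map $g$ has no fixed point in $[0,u_1]$, since the orbit of $0$ leaves $V$. Hence $v\ge v_+-o(1)$. With Lemma~\ref{lem:high}(a), this shows that $r$ is bounded below whenever $L\ge2$.

(a) We have $u_j^\ell\le3u_{j-1}$ for $1\le j\le L$. Therefore $u_j\le\max\{u_{j-1}/2,\,6^{1/(\ell-1)}\}$, which gives the first bound. The second is $u_L<r$. For the third, either $\Psi\le C$, or the cascade is high with $T\le2$, in which case $r\le2u_L$.

(b) If $L=1$, only the bound on $\Psi$ in a high cascade needs proof. There $u_0\le2u_1^\ell$, so $r>u_1\to\infty$ and $T$ is large. Now let $L\ge2$. By \eqref{eq:derivative} there is $\delta'>0$, depending only on $\delta$ and $\ell$, such that $v\ge v_++\delta'$ in the low case and $r^{\ell-1}\ge2+\delta'$ in the high case. In the high case $T$ is then bounded away from $1$, so $\Psi\le C$. In both cases \eqref{eq:model} gives $g(X)\ge X/\theta$ on $[r,u_1]$, for a fixed $\theta<1$. Hence $u_j\le\theta u_{j-1}$ for $1\le j\le L-1$.
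\end{proof}

The next lemma bounds the time that orbits spend in an almost restrictive interval.

\begin{lemma}\label{lem:trap}
For $\varphi\in\cC(U')$ we have $\int_{U'}G\varphi\le C\,G\varphi(0)\,|U'|+CL\int_{U'}\varphi$.
\end{lemma}

\begin{proof}
We may assume that the cascade is high. The left side is $\sum_\bw\int_{\psi_\bw(U')}\varphi$. For each $n$, at most two words of length $n$ have all letters after the first equal to $+$. By Lemma~\ref{lem:high}(c), these words contribute at most
\[ 2\sum_{n\ge0}\min\{1,C\Lambda^L\lambda^{-n}\}\int_{U'}\varphi\le CL\int_{U'}\varphi. \]
Every other word is uniquely of the form $\bw'\bw''$ with $\bw''=(\pm,-,+,\dots,+)$. For fixed $\bw''$, the sum over $\bw'$ is the integral of $G\varphi$ over $\psi_{\bw''}(U')\subset\{g\le0\}$. Now apply \eqref{eq:middle}, and sum over $\bw''$ using Lemma~\ref{lem:high}(c).
\end{proof}

\subsection{Universality of the weights}

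For $T>1$, put
\[ P_T(X)=(T+1)|X|^\ell-T,\qquad \mathsf S_\ell(T)=\sum_{j\ge0}\ \sum_{X\in\mathbb R,\ P_T^j(X)=0}\frac1{|DP_T^j(X)|}. \]
For a high cascade, let $T_k$ be the number $T$ of Lemma~\ref{lem:high}.

\begin{proposition}\label{prop:universal}
For high cascades, $\Psi_k=\mathsf S_\ell(T_k)\bigl(1+O(\e_{k-1}^{1/(3\ell+2)})\bigr)$. Hence, if $\e_k$ decays exponentially, one may replace $\Psi_k$ by $\mathsf S_\ell(T_k)$ in Theorem~\ref{thm:main}.
\end{proposition}

\begin{proof}
Rescale $X$ so that $\beta=1$. Computing $\Psi$ in this coordinate changes it by a factor $1+O(\eta)$. The proof of Lemma~\ref{lem:high}(d) applies also to $P_T$, and this gives the claim when $\gamma\le\eta^{1/(3\ell+2)}$.

Suppose that $\gamma>\eta^{1/(3\ell+2)}$. Let $\cL_T$ be the operator $\cL$ of $P_T$, and put $\Phi=\sum_j\cL_T^j1$. This function satisfies \eqref{K1} on $(-T,T)$, and $T/(T-1)\le\gamma^{-\ell}$. So on $[-1,1]$ we have $\Phi\le C\gamma^{-2\ell-1}$, and $\log\Phi$ has Lipschitz constant $O(\gamma^{-\ell})$. By \eqref{eq:model}, the inverse branches of $g$ and of $P_T$ agree on $[-1,1]$ up to factors $1+O(\eta)$, and so do their derivatives. Therefore $\cL\Phi=(1+O(\eta\gamma^{-\ell}))(\Phi-1)$, and
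\[ \Phi-\cL\Phi=1+O(\eta\gamma^{-3\ell-1})\qquad\text{on }[-1,1]. \]
Apply $\sum_j\cL^j$ and evaluate at $0$. The left side telescopes to $\Phi(0)=\mathsf S_\ell(T)$, because $\cL^n1(0)\to0$.
\end{proof}

\section{The density at the critical point}\label{sec:density}

\subsection{The induced map}

For $x\in V_0$, let $\tau(x)\in[1,\infty]$ be the first positive $U_0$-time $t$ with $x_t\in V_0$. Put $F(x)=f^{\tau(x)}(x)$ when $\tau(x)$ is finite. By Lemma~\ref{lem:rules}(b), each branch of each iterate of $F$ extends to a diffeomorphism from a subinterval of $V_0$ onto $U_0$. So these branches map onto $V_0$ with uniformly bounded distortion, and $\log|F'|\ge1$.

For a critical piece $Y\subset V_0$, define $\Phi_Y$ and $\fm(Y)$ by
\[ \int_A\Phi_Y=\int_{V_0}\#\{\text{$Y$-times }0\le s<\tau(x)\text{ with }x_s\in A\}\,dx\quad(A\subset Y),\qquad \fm(Y)=\int_Y\Phi_Y. \]
The set $\{\tau=t\}$ is a union of pieces of depth $t+p_0$. Hence the condition $s<\tau$ is constant on each component of $f^{-s}(Y)$ in $V_0$, and $\Phi_Y\in\cC(Y)$. By Lemma~\ref{lem:rules}(c),
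\begin{equation}\label{eq:bound}
 s<\tau(x),\ x_s\in Y\quad\Longrightarrow\quad s+d(Y)<\tau(x).
\end{equation}
Put $\Phi_0=1$, and $\Phi_k=\Phi_{U_k}$ for $k\ge1$. Let $\rho_k=\Phi_k(0)$. For all $k\ge0$, the restriction of $\Phi_k$ to $V_k$ is the density of $U_k$-times before $\tau$. By \eqref{K1},
\begin{equation}\label{eq:flat}
 \Phi_k=(1+O(\e_k))\rho_k\qquad\text{on }V_k.
\end{equation}

Let $\gap(Y)$ be $d(Y)$ minus the depth of the next larger critical piece. For $0\le j<L$, the gaps of the critical pieces $I_{m+j+1}\subset Y\subsetneq I_{m+j}$ add up to $p$. Put $b(x)=\sup\{t<\tau(x):x_t\in V_0\}$.

\begin{lemma}\label{lem:count}
With the sum taken over all critical pieces $Y\subset V_0$,
\[ \int_{V_0}b\ \le\ \sum_Y\gap(Y)\,\fm(Y)\ \le\ \int_{V_0}\tau. \]
\end{lemma}

\begin{proof}
Call a visit $t<\tau(x)$ to $U_0$ \emph{bound} if it is not a $U_0$-time. Let $s$ be the earliest time at which its pullback is critical, and let $Y$ be that pullback. Then $s$ is a $Y$-time and $t=s+d(Y)$. By \eqref{eq:bound}, this is a bijection between bound visits and pairs $(s,Y)$ in which $s<\tau(x)$ is a $Y$-time.

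Up to time $d(Y)$, the points $x_s$ and $c$ visit $U_0$ simultaneously. So $\gap(Y)$ is the time elapsed at $t$ since the previous visit to $U_0$. This proves the second inequality. For the first, note that every visit to $U_0$ in $(0,b(x)]$ is bound. Otherwise, by Lemma~\ref{lem:rules}(a),(b), the first visit to $V_0$ from then on would be a $U_0$-time earlier than $\tau(x)$.
\end{proof}

\subsection{Passing from one level to the next}

Fix $k$. Let $\Omega$ be the set of $y\in U'$ such that $g(y)\notin U'$ and the first visit of $y$ to $V$ after time $Lp$ exists and is not a $U$-time of $y$. These are the points that come back to $V$ while still following the critical orbit.

\begin{lemma}\label{lem:omega}
We have $V'\subset\Omega\subset H$, and $\int_\Omega\varphi\le C\e^{1/\ell}\int_H\varphi$ for every $\varphi\in\cC(U')$. In particular $|V'|\le C\e^{1/\ell}|H|$.
\end{lemma}

\begin{proof}
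Let $t_1<\dots<t_n$ be the visits of $c$ to $U$ after time $Lp$, up to the first one that lies in $V$. They are fresh. Let $Z_i$ be the pullback of $U$ from time $t_i$ to time $0$. By Lemma~\ref{lem:rules}(d), $Z_i\subset H$, and $f^{t_i-1}$ maps a neighborhood of $f(Z_i)$ diffeomorphically onto $U$.

Let $y\in\Omega$, and let $t$ be the visit in the definition of $\Omega$. It is fresh, and the orbit of $y$ avoids $U'$ at the times $1,\dots,t-1$. So the pullback of $U$ is critical at time $0$. Then $y$ and $c$ pass through the same return domains to $U$ before time $t$. Hence $t=t_i$ for some $i$, and
\[ \Omega=\bigcup_{i=1}^n\bigl(Z_i\cap f^{-t_i}(V)\bigr). \]
The last set of this union contains $V'$.

Work on one side of $c$, where $f^{t_i}$ is monotone on $Z_i$. If $J_i=Z_i\cap f^{-t_i}(V)$ is nonempty, it is followed, in the direction away from $c$, by an interval $J_i'\subset Z_i$ that is mapped onto a component of $U\setminus V$. For $i<n$, the set $f^{t_i}(Z_{i+1})$ misses $V$, so $Z_{i+1}$ lies between $c$ and $J_i$. Therefore the intervals $J_i'$ are pairwise disjoint.

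By \eqref{K1}, $|f(J_i)|\le C\e|f(J_i')|$. By \eqref{eq:fold}, $|J_i|\le C\e^{1/\ell}|J_i'|$. By \eqref{K2}, $\int_{J_i}\varphi\le C\e^{1/\ell}\int_{J_i'}\varphi$. Summing over $i$ and over both sides gives the estimate.
\end{proof}

Let $Y$ be a critical piece with $U'\subset Y\subset U$. A $Y$-time $s$ is of \emph{type I} if it is a $U$-time. It is of \emph{type II} if $s-p$ is a $U'$-time. Otherwise it is of \emph{type III}. By Lemma~\ref{lem:rules}(e), the first two types exclude each other, and type II occurs only if $c_p\notin Y$.

\begin{lemma}\label{lem:types}
Every $Y$-time $s$ of type III is preceded by a $U'$-time. If $s_0$ is the last one, then $g(x_{s_0})\notin U'$, and the map $s\mapsto s_0$ is injective. If $Y=U'$, then $x_{s_0}\in\Omega$.
\end{lemma}

\begin{proof}
We first prove the following statement.

\smallskip
($*$) \emph{Let $s$ be a $Y$-time. Let $s_1\le s$ be either $0$, a $Y$-time, or a $U$-time. If $[s_1,s)$ contains no $U'$-time, then $s$ is of type I, or else $s=s_1$ is a positive $Y$-time.}
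\smallskip

We may assume $s_1<s$. The orbit avoids $U'$ during $[s_1,s)$, because its first visit would be a $U'$-time by Lemma~\ref{lem:rules}(a),(b). If $s$ were not fresh, then $s-p\ge s_1$ and $x_{s-p}\in U'$ by Lemma~\ref{lem:rules}(e). So $s$ is fresh. By Lemma~\ref{lem:rules}(d), the pullback of $U$ is not critical during $[s_1,s)$. By Lemma~\ref{lem:rules}(b), $s$ is a $U$-time. This proves ($*$).

With $s_1=0$, statement ($*$) shows that $s_0$ exists. It also shows that there is no $Y$-time in $(s_0,s)$, which gives injectivity. If $g(x_{s_0})\in U'$, then $s_0+p$ is a $U'$-time and is the next visit to $U$. In that case $s=s_0+p$ would be of type II.

Finally, let $Y=U'$. By \eqref{eq:exit} we have $s>s_0+Lp$. Let $s_1\le s$ be the first visit to $V$ after $s_0+Lp$. If $x_{s_0}\notin\Omega$, then $s_1$ is a $U$-time by Lemma~\ref{lem:rules}(b). Then $s$ is of type I, directly if $s=s_1$ and by ($*$) otherwise.
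\end{proof}

\begin{proposition}\label{prop:density}
We have $\rho_{k+1}=(1+O(\e_k^{1/\ell}))\Psi_k\rho_k$, and hence $\rho_k\asymp\Pi_k$. Moreover,
\begin{equation}\label{eq:massU}
 \int_H\Phi_{k+1}\le C\,\Pi_{k+1}|H|,\qquad \fm(U')\le C\,\Pi_k(L+\Psi)|U'|.
\end{equation}
For every critical piece $U'\subset Y\subsetneq U$,
\begin{equation}\label{eq:massY}
 \int_Y\Phi_k\le\fm(Y)\le\int_Y\Phi_k+\mathbf 1_{\{c_p\notin Y\}}\,\fm(U')+C\,\Pi_k|U'|.
\end{equation}
\end{proposition}

\begin{proof}
Assume inductively that $\rho_k$ is finite. The type of a $U'$-time $s$ is constant on each component of $f^{-s}(U')$. So the density $\chi$ of the $U'$-times of type III before $\tau$ belongs to $\cC(U')$. By \eqref{eq:bound}, the times of type II have density $\cL\Phi_{k+1}$. Tracing each of them back to a time of type I or III, we get
\begin{equation}\label{eq:renewal}
 \Phi_{k+1}=G\Phi_k+G\chi\qquad\text{on }U'.
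\end{equation}

We claim that $\int_HG1\le C\Psi|H|$. This follows from \eqref{K1} if $|H|\le|U'|/2$, and from \eqref{eq:flux} and $\Psi\ge1$ otherwise. Lemmas~\ref{lem:omega} and~\ref{lem:types}, together with \eqref{eq:flux} and \eqref{eq:flat}, now give
\[ \int_{U'}\chi\le\int_\Omega\Phi_{k+1}\le C\e^{1/\ell}\int_H\Phi_{k+1}\le C\e^{1/\ell}\Bigl(\rho_k\Psi|H|+\int_{U'}\chi\Bigr). \]
The same inequalities hold if we count only the times up to a fixed bound, and then all the integrals are finite. So we may absorb the last term and let the bound tend to infinity. We obtain
\begin{equation}\label{eq:chi}
 \int_{U'}\chi\le C\e^{1/\ell}\rho_k\Psi|H|\le C\e^{1/\ell}\rho_k|U'|.
\end{equation}

By \eqref{eq:flux}, $G\chi(0)\le C\e^{1/\ell}\rho_k\Psi$. By \eqref{eq:flat}, $G\Phi_k(0)=(1+O(\e))\rho_k\Psi$. This proves the recursion, and \eqref{G} gives $\rho_k\asymp\Pi_k$. The first bound in \eqref{eq:massU} was obtained along the way. The second follows from \eqref{eq:renewal}, \eqref{eq:chi} and Lemma~\ref{lem:trap}.

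The three terms on the right of \eqref{eq:massY} correspond to the three types. For type III, Lemma~\ref{lem:types} bounds the total mass by
\[ \int_{U'\setminus g^{-1}(U')}\Phi_{k+1}\le\int_{U'}(\Phi_k+\chi)\le C\,\Pi_k|U'|. \qedhere \]
\end{proof}

\section{Shrinking of critical pieces}\label{sec:shrink}

Before it returns to $U_{k+1}$, the critical orbit may pass any number of times through the earlier cascades. We show that the critical pieces nevertheless shrink at a definite rate on the time scale
\[ D_k=d_{k+1}+\log(1/|H_k|). \]

\begin{proposition}\label{prop:shrink}
Every critical piece $Y$ with $V_{k+1}\subset Y\subset H_k$ satisfies
\[ d(Y)\le CD_k\log\bigl(e|H_k|/|Y|\bigr). \]
\end{proposition}

Write $d=d_{k+1}$. The main step is the following lemma.

\begin{lemma}\label{lem:halve}
There is an integer $M$, independent of $k$, with the following property. If $Md\le t<p_{k+1}$ and $c_t\in V_0$, then there are critical pieces $Z'\subset Z$, with depths in $[t-(M-2)d,\,t+d]$, such that $|Z'|\le|Z|/2$.
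\end{lemma}

\begin{proof}
Fix a small $\eta_0>0$ with the following property: if an $\eta_0$-deep pair is pulled back with at most two critical steps, the resulting pair has length ratio at most $1/2$. We may assume that $V_j$ is $\eta_0$-deep in $U_j$ for all $j\ge0$. By Lemma~\ref{lem:high}(c), there is an integer $N$ such that, in every high cascade $j$, the interval $\psi_\bw(U_{j+1})$ is $\eta_0$-deep in $U_{j+1}$ for all words of length $NL_j$. Put $M=7N+15$.

For $0<s<p_{k+1}$ with $c_s\in V_0$, let $\lev(s)\le k$ be the largest $j$ with $c_s\in V_j$. Put $\Delta_j=d_{\min\{j+2,k+1\}}$. Every critical piece that contains $c_s$ has depth less than $\Delta_{\lev(s)}$. By \eqref{eq:depth}, $\sum_{j\le k}\Delta_j\le6d$.

Start with $t^*=t$. As long as there is $s\in(0,t^*)$ with
\[ \lev(s)>\lev(t^*)\qquad\text{and}\qquad t^*-s\le(N+2)\Delta_{\lev(s)}, \]
replace $t^*$ by $s$. The level increases at each move, so the procedure stops at some $t^*\ge t-6(N+2)d$. Let $j=\lev(t^*)$. If $0<s<t^*$ and $\lev(s)>j$, then $\Delta_{\lev(s)}\ge d_{j+1}$, and therefore $t^*-(N+1)d_{j+1}-s>\Delta_{\lev(s)}$. This has the following consequence.

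\smallskip
($**$) \emph{A pullback along the critical orbit from a time in $[t^*-(N+1)d_{j+1},\,t^*]$ is not critical at any earlier time $s>0$ with $c_s\in V_{j+1}$.}
\smallskip

Let $i\le(N+1)L_j$ be the largest integer such that $c_{t^*},c_{t^*-p_j},\dots,c_{t^*-ip_j}$ all lie in $V_j$. Put $t'=t^*-ip_j$. This time lies in the range of ($**$).

Suppose first that $i<(N+1)L_j$. Then $t'$ is a fresh visit to $U_j$. Pull back the pair $V_j\subset U_j$ from time $t'$. Assume that the pullback of $U_j$ is critical at two times $0<s'<s<t'$. By Lemma~\ref{lem:rules}(d), the piece at time $s$ lies in $U_{j+1}$. Then the piece at time $s'$ lies in $V_{j+1}$, contrary to ($**$). So there are at most two critical steps, including the one at time $0$.

Suppose now that $i=(N+1)L_j$. Then $c_{t'}$ and its first $NL_j$ images under $g_j$ lie in $U_{j+1}$. Hence cascade $j$ is high, and $c_{t'}\in\psi_\bw(U_{j+1})$ for a word of length $NL_j$. Pull back the pair $\psi_\bw(U_{j+1})\subset U_{j+1}$ from time $t'$. By Lemma~\ref{lem:rules}(a) and ($**$), the only critical step is at time $0$.

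In both cases we obtain critical pieces $Z'\subset Z$ with $|Z'|\le|Z|/2$. Their depths lie between $t'\ge t-(7N+13)d$ and $t^*+d_{j+1}\le t+d$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:shrink}]
Put $n=d(Y)-d$, so that $n\le p_{k+1}$. We may assume $n>1$. Cover the times $t\in[1,n)$ with $c_t\in V_0$ by disjoint blocks of length $Md$, each starting at the first such time not yet covered. Let $\nu$ be the number of blocks.

Apply Lemma~\ref{lem:halve} to the starting time of every block but the first. The resulting ranges of depths are disjoint and lie in $[2d,d(Y)]$. A critical piece of depth at least $d+p_k$ lies in $H_k$, because its image under $g_k$ lies in a piece of depth at least $d$ containing $c_{p_k}\notin U_{k+1}$. Hence
\begin{equation}\label{eq:blocks}
 |Y|\le2^{1-\nu}|H_k|.
\end{equation}

It remains to bound the time outside the blocks. Let $P$ be the piece of depth $d(Y)-1$ that contains $c_1$. Then $|P|\ge|Y|^\ell/C$. For $1\le t<n$, the interval $f^{t-1}(P)$ lies in a piece of depth greater than $d$ that contains $c_t$. So it misses $U_{k+1}$, and it misses $V_0$ when $t$ is outside the blocks. In particular $f^{n-1}$ is monotone on $P$, and $|Df^{n-1}(z)|\le1/|P|$ for some $z\in P$.

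We estimate this derivative by \eqref{eq:NP} on each block, and by Theorem~\ref{thm:known}(b) on each of the at most $\nu+1$ remaining stretches. This gives
\[ \frac{n-1-\nu Md}C-C(\nu+1)D_k\le\log|Df^{n-1}(z)|\le C+\ell\log\frac1{|Y|}. \]
Together with \eqref{eq:blocks}, this proves the proposition.
\end{proof}

\section{Absolutely continuous invariant probability measures}\label{sec:existence}

In Theorem~\ref{thm:main}, it is clear that (2) implies (3). In this section we prove that (3) implies (1).

For $0<y\le1$, put $\Theta_k(y)=y\,(p_k+\log(1/y))$. This function is increasing, and $\Theta_k(ay)\le a\log(e/a)\,\Theta_k(y)$ for $0<a\le1$. Define
\[ A_k=\Pi_k\Bigl(\sum_{j=1}^{L}\Theta_k(|I_{m+j}|)+\Psi\,\Theta_k(|U'|)\Bigr),\qquad B_k=\Pi_k\Theta_k(|V|),\qquad E_k=\Pi_{k+1}D_k|H|. \]
Note that $A_k\ge\Pi_k(L+\Psi)\Theta_k(|U'|)$.

\begin{lemma}\label{lem:sum}
We have
\begin{equation}\label{eq:recursion}
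 E_k\le CA_k,\qquad A_k\le CB_k+C\,\mathbf 1_{\{k\in\cK_\delta\}}W_k,\qquad B_{k+1}\le C\e_k^{1/(2\ell)}E_k.
\end{equation}
Consequently, if $\sum_{k\in\cK_\delta}W_k<\infty$, then $\sum_kA_k<\infty$.
\end{lemma}

\begin{proof}
By \eqref{eq:flux} and \eqref{eq:depth}, $\Psi|H|d_{k+1}\le CLp|U'|$. Also $\Psi|H|\log(1/|H|)\le\Psi\,\Theta_k(|U'|)$. This gives the first inequality. The second follows from Lemma~\ref{lem:sizes}, since $\Theta_k(|c_p|)\le Cp|c_p|$ by \eqref{eq:NP}.

For the third, put $\xi=|V'|/|H|$. Proposition~\ref{prop:shrink}, applied to $V'$, gives
\[ p_{k+1}+\log(1/|V'|)\le CD_k\log(e/\xi). \]
Hence $B_{k+1}\le C\xi\log(e/\xi)E_k$, and $\xi\le C\e_k^{1/\ell}$ by Lemma~\ref{lem:omega}.

For large $k$, the three inequalities give $B_{k+1}\le\frac12B_k+\mathbf 1_{\{k\in\cK_\delta\}}W_k$. The last claim follows.
\end{proof}

Put $\zeta(x)=\sup_{s<\tau(x)}\log(1/|x_s|)$.

\begin{lemma}\label{lem:integrable}
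If $\sum_kA_k<\infty$, then $\tau$ is finite almost everywhere, and $b$ and $\zeta$ are integrable on $V_0$.
\end{lemma}

\begin{proof}
We bound the sum in Lemma~\ref{lem:count}, applying \eqref{eq:massY} to the pieces $U_{k+1}\subset Y\subsetneq U_k$. Their gaps add up to $Lp$, and the gaps of those with $c_p\notin Y$ add up to at most $p$. By \eqref{eq:massU}, the last two terms of \eqref{eq:massY} therefore contribute at most $CA_k$. By \eqref{eq:flat}, so does the first term, summed over the pieces $Y\subsetneq V_k$.

What is left is the first term for the pieces $V_k\subset Y\subsetneq U_k$. For $k=0$ it equals $p_0|V_0|$. For the other levels we shift the index, and estimate
\[ \sum_{V'\subset Y\subsetneq U'}\gap(Y)\int_Y\Phi_{k+1}. \]
The pieces of depth less than $d_{k+1}+p$ contribute at most $p\,\fm(U')\le CA_k$. The others lie in $H$. For them, \eqref{K3} and \eqref{eq:massU} give $\int_Y\Phi_{k+1}\le C\,\Pi_{k+1}|Y|$. By Proposition~\ref{prop:shrink},
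\[ \sum_{V'\subset Y\subset H}\gap(Y)|Y|=\int_H\ \sum_{\substack{V'\subset Y\subset H\\ y\in Y}}\gap(Y)\,dy\le CD_k\int_H\log\frac{e|H|}{|y|}\,dy\le CD_k|H|. \]
So they contribute at most $CE_k\le CA_k$. Thus $b$ is integrable. Almost every orbit visits $V_0$ infinitely often, so $\tau$ is finite almost everywhere.

For almost every $x$ there is a deepest interval $I_n$ visited before time $\tau(x)$. By Lemma~\ref{lem:rules}(a), all these visits to $I_n$ are $I_n$-times. Using \eqref{K3}, we get
\[ \int_{V_0}\zeta\le C+\sum_{n>m(0)}\int_{I_n}\Phi_{I_n}(y)\log\frac1{|y|}\,dy\le C+C\sum_{n>m(0)}\fm(I_n)\log\frac1{|I_n|}. \]
For $1\le j<L$ we have $c_p\in I_{m+j}$, so $\fm(I_{m+j})\le C\,\Pi_k|I_{m+j}|$ by \eqref{eq:massY}. For $j=L$ we use \eqref{eq:massU}. Hence the last sum is at most $C\sum_kA_k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, \textup{(3)}$\Rightarrow$\textup{(1)}]
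By the two lemmas, $F$ is defined almost everywhere and $b+\zeta$ is integrable. The orbit of $x$ avoids $V_0$ at the times strictly between $b(x)$ and $\tau(x)$. Apply \eqref{eq:NP} up to time $b(x)$, and Theorem~\ref{thm:known}(b) afterwards. Since $\log|F'|\ge1$, we obtain
\[ \tau\le C\bigl(\log|F'|+b+\zeta\bigr). \]

The map $F$ is expanding, with full branches and bounded distortion. So it has an ergodic invariant probability whose density is bounded above and below \cite[Chapter~V]{MS}. By Birkhoff's theorem, for almost every $x$ and all large $n$,
\[ \sum_{i<n}(b+\zeta)(F^i(x))\le Cn\le C\log|DF^n(x)|. \]
Hence $\sum_{i<n}\tau(F^i(x))\le C\log|DF^n(x)|$. The upper Lyapunov exponent of $f$ is therefore positive almost everywhere in $V_0$, and Theorem~\ref{thm:known}(d) gives an acip.
\end{proof}

\section{Nonexistence of an acip}\label{sec:nonexistence}

We now show that there is no acip when the series in Theorem~\ref{thm:main}(2) diverges. The first step is a version of Bruin's necessary condition \cite{Br95a}. We include a proof for our induced map.

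\begin{lemma}\label{lem:kac}
If $f$ has an acip and the level $0$ is sufficiently deep, then $\int_{V_0}\tau<\infty$.
\end{lemma}

\begin{proof}
Let $\hat\mu$ be the natural extension of the acip. Let $\hat V$ be the set of orbits $(y_n)_{n\in\mathbb Z}$ such that $y_0\in V_0$ and the pullback of $U_0$ is not critical at any negative time.

By Theorem~\ref{thm:known}(e), there is $\sigma>0$ such that the $\sigma$-neighborhood of $y_0$ pulls back diffeomorphically for a set of orbits of positive measure. By Theorem~\ref{thm:known}(a), we may assume that all pieces are shorter than $\sigma$. Almost every such orbit enters $V_0$ at a nonnegative time, and the first entry is a $U_0$-time of $y_0$. At that moment the shifted orbit lies in $\hat V$. So $\hat\mu(\hat V)>0$.

As in Lemma~\ref{lem:rules}(b), the first return time to $\hat V$ is $\tau(y_0)$. Hence $\hat\mu|_{\hat V}$ projects to a nonzero absolutely continuous $F$-invariant measure, and $\tau$ is integrable for this measure by Kac's formula.

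The domain of $F$ has full measure in $V_0$. Otherwise, by bounded distortion, the measure of the domain of $F^n$ would tend to zero. Therefore the projected measure is a multiple of the unique absolutely continuous invariant probability of $F$, whose density is bounded below.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, \textup{(1)}$\Rightarrow$\textup{(2)}]
For $1\le j<L$, the critical pieces $I_{m+j}\subset Y\subsetneq I_{m+j-1}$ have total gap $p$. By \eqref{eq:flat} and Proposition~\ref{prop:density}, each of them satisfies $C\,\fm(Y)\ge\Pi_k|I_{m+j}|\ge\Pi_k|c_p|$. Lemmas~\ref{lem:count} and~\ref{lem:kac} give
\begin{equation}\label{eq:nec1}
 \sum_k\Pi_k(L_k-1)\,p_k|c_{p_k}|<\infty.
\end{equation}

Next, to each $U_{k+1}$-time $s<\tau(x)$ with $x_s\notin V_{k+1}$, assign the time interval $[s,s+p_k)$. By \eqref{eq:bound}, it lies in $[0,\tau(x))$. We claim that these intervals, for all $s$ and $k$, are pairwise disjoint. The time $s$ determines $k$, because the sets $U_{k+1}\setminus V_{k+1}$ are disjoint. Suppose that $s'\in(s,s+p_k)$ is a $U_{k'+1}$-time. Lemma~\ref{lem:rules}(c), with $Y=V_k$, gives $d_{k'+1}>d_k$. So $x_{s'}\in U_k$, whereas the return time of $x_s$ to $U_k$ is $p_k$. This proves the claim. By \eqref{K2},
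\begin{equation}\label{eq:nec2}
 \sum_k\Pi_k\Psi_k\,p_k|U_{k+1}|\le C\sum_kp_k\int_{U_{k+1}\setminus V_{k+1}}\Phi_{k+1}\le C\int_{V_0}\tau<\infty.
\end{equation}

When $L_k\ge2$, Lemma~\ref{lem:sizes}(a) bounds $W_k$ by a constant times the sum of the $k$-th terms of \eqref{eq:nec1} and \eqref{eq:nec2}. This completes the proof of Theorem~\ref{thm:main}.
\end{proof}

\section{Applications of the criterion}\label{sec:applications}

Our examples are maps $x^2+a$, constructed with the topological phase-parameter relation of \cite[\S2]{AM}. A \emph{landing domain} in $I_n$ is a component of the set of points of $I_n$ whose orbit meets $I_{n+1}$ at some nonnegative time. The relation allows us to choose, successively for each $n$, the landing domain in $I_n$ that contains $\cR_n(c)$. Each choice selects a parameter interval, compactly contained in the previous one, over which the next interval of the nest moves continuously. If infinitely many choices are noncentral, the limit map is nonrenormalizable and $c$ is recurrent.

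Thus, once the earlier cascades and hence $p_k$ are fixed, we may choose the type and the length of cascade $k$. We may also choose the path by which $g_k^{L_k}(c)$ reaches $U_{k+1}$. For quadratic polynomials the constants of \S\ref{sec:cascade} and of Lemma~\ref{lem:omega} are absolute, and those estimates hold as soon as $\e_{k-1}$ and $\e_k$ are smaller than an absolute constant. The coordinate of \S\ref{sec:cascade} is $X=\pm K_kx$, where $K_k=|Df^{p_k-1}(c_1)|$. So $u_0\le CK_k$. In a high cascade, Lemma~\ref{lem:high}(a) gives $r-\beta<u_{L-1}-\beta\le2^{1-L}u_0$. By Lemma~\ref{lem:high}(d),
\begin{equation}\label{eq:lowerPsi}
 \Psi_k\ge C^{-1}\bigl(2^{L_k}/K_k\bigr)^{1/2}.
\end{equation}

\subsection{Derivatives along the critical orbit}

\begin{proof}[Proof of Theorem~\ref{thm:values}]
If $Df^{p_k}(c_1)$ accumulates at neither $\alpha_-$ nor $\alpha_+$, then $\cK_\delta$ is finite for some $\delta>0$, and Theorem~\ref{thm:main} gives an acip.

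For the examples, choose $L_k\ge\exp(p_k^2)$ for all $k$. By \eqref{eq:NP}, $W_k\to\infty$, so there is no acip. Since $|c_p|\le|I_{m+L-1}|$, Lemma~\ref{lem:sizes}(b) and \eqref{eq:NP} show that each $\cK_\delta$ contains all large $k$. By \eqref{eq:derivative}, $Df^{p_k}(c_1)$ tends to $1/2$ if all the cascades are low, and to $-4$ if all are high.

In the high case we must also control the other times. We use the original numbering of the cascades, and regard $I_0\supset I_1$ as a cascade of length one with index $0$. Start with $a$ very close to $-2$, with $\cR_0(c)$ in a return domain of return time two, and with $\cR_0^2(c)\in I_1$. Then $\e_0$ and $\e_1\le C\e_0^{1/2}$ are as small as we wish. Also $|\cR_0(c)|$ is close to $(2-\sqrt2)^{1/2}$, so $|f'(c_n)|>1$ for $0<n<p_1$.

Suppose inductively that $|Df^n(c_1)|\ge1$ for $n<p=p_k$. Fix a noncentral return domain to $U_k$ on the side of $g(\partial V)$, independently of $L$. Require that $g^L(c)$ lie in it and enter $U_{k+1}$ at its first return to $U_k$. For $1\le i<L$ we have $|X(c_{ip})|\ge r\ge2-O(\e_{k-1})$. The distortion bound on $f(V)$ and the inductive hypothesis then give
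\[ |Df^n(c_1)|\ge\bigl(4-O(\e_{k-1})\bigr)^i\qquad\text{for }ip\le n<(i+1)p. \]
The remaining times $Lp\le n<p_{k+1}$ are spent outside $V_k$, and their number does not depend on $L$. So for these times $|Df^n(c_1)|\ge\kappa3^L$, with $\kappa>0$ independent of $L$. By \eqref{eq:flux} and \eqref{eq:lowerPsi}, $\e_{k+1}\le|H|/|U'|\to0$ as $L\to\infty$. Taking $L_k$ large enough, we continue the induction and obtain $\liminf_n|Df^n(c_1)|=4$.
\end{proof}

\subsection{Lengths of the cascades}

\begin{proof}[Proof of Theorem~\ref{thm:lengths}]
We have $\Psi|H|\le C|V|$ by \eqref{eq:flux}, and $\log\Psi\le CL$ by Lemma~\ref{lem:high}(d). Hence
\[ \Psi|H|\log\frac1{|H|}=\Psi|H|\Bigl(\log\frac1{|V|}+\log\frac{|V|}{\Psi|H|}+\log\Psi\Bigr)\le C|V|\Bigl(\log\frac1{|V|}+L\Bigr). \]
With \eqref{eq:depth}, this gives $E_k\le CL_kB_k$. By \eqref{eq:recursion}, $B_{k+1}\le CL_k\e_k^{1/(2\ell)}B_k$. Theorem~\ref{thm:decay} and the first hypothesis now give $B_k\le e^{-\kappa k^2}$ for some $\kappa>0$ and all large $k$. The two hypotheses give $L_k+\Psi_k=e^{o(k^2)}$. Since $W_k\le(L_k+\Psi_k)B_k$ when $L_k\ge2$, the series of Theorem~\ref{thm:main} converges.

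To prove optimality, we separate long cascades by long runs of Fibonacci combinatorics. Call $k$ a \emph{Fibonacci level} if the cascades $k-1$ and $k$ are high, $L_k=1$, and $g_{k-1}(c_{p_k})\in V_k$. Such a level can be chosen after any high cascade. At a Fibonacci level $p_{k+1}=p_k+p_{k-1}$, and \eqref{eq:model} gives
\[ K_k\asymp\frac1{\e_k|V_k|},\qquad K_{k+1}\le CK_kK_{k-1}|U_k|. \]
For three consecutive Fibonacci levels these relations yield $\e_{k+1}^2\ge\e_k\e_{k-1}/C$. The constants are absolute at all sufficiently deep levels of the limit map.

By compactness of the parameter intervals, the choices made up to the first few levels of a run give a positive lower bound for the corresponding $|V_j|$. So $\e_j\ge\kappa C^{-j}$ throughout the run, where $\kappa>0$ does not depend on the length of the run. We may therefore continue the run up to a level $k$ with $K_k\le e^{C_0k^2}$, where $C_0$ is absolute. We also take $k$ larger than twice the index at which the run began.

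At this level we insert a long cascade, and then we start a new run. The proof of Lemma~\ref{lem:sizes} shows that $|c_{p_k}|\ge1/(5K_k)$. In the first example, the long cascades are low, with $L_k=\lceil e^{C_0k^2}\rceil$. In the second they are high, with $L_k=\lceil5C_0k^2\rceil$, so that $\Psi_k\ge K_k/C$ by \eqref{eq:lowerPsi}. In both examples $W_k$ is bounded below along the long cascades, so there is no acip.

All other cascades have length one. In the first example $\sum_{j\le k}\log L_j=O(k^2)$ and the high cascades are bounded. In the second, $\sum_{j\le k}\log L_j=o(k^2)$ and $L_k=O(k^2)$.
\end{proof}

\subsection{Long-branched maps}

An integer $n\ge1$ is a \emph{cutting time} if there is a point $z$ with $f^n(z)=c$ such that $f^n$ is monotone between $c$ and $z$. The kneading map is bounded exactly when the differences of consecutive cutting times are bounded; see \cite{Br95b}.

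\begin{proof}[Proof of Theorem~\ref{thm:long}]
It is enough to prove that \eqref{G} holds and that all deep cascades are low. If $n<n'$ are consecutive cutting times, then a point between $c$ and $c_n$ is mapped to $c$ by $f^{n'-n}$. Since $n'-n$ is bounded and $c$ is not periodic, we can choose $U_0$ so that $c_n\notin U_0$ for every cutting time $n$. A high cascade would make $p_k$ a cutting time. So all cascades with $k\ge0$ are low.

We claim that $t$ is a $U_0$-time of $x$ whenever $x_t=c$. Otherwise, let $s<t$ be the last time at which the pullback of $U_0$ is critical. Then $t-s$ is a cutting time with $c_{t-s}\in U_0$, which is impossible.

Let $n_k$ be the least return time of a point of $U_k$ to $U_k$. Since the cascades are low, \eqref{eq:exit} gives $n_{k+1}\ge L_kp_k+n_k$. Hence $p_k\ge n_k>d_k$. So the critical piece $Z$ of depth $p_k$ lies in $U_k$.

The piece of depth $p_k-1$ around $c_1$ contains an interval that $f^{p_k-1}$ maps onto $U_k$. By the claim, this piece is mapped diffeomorphically onto $U_0$. Thus the pair $V_k\subset Z$ is a pullback of the pair $U_k\subset U_0$ with a single critical step. It follows that $\e_k\le C|U_k|^{1/\ell}$. Since $|U_{k+1}|\le\e_k|U_k|$ and $|U_k|\to0$, the sequence $\e_k$ decays faster than any exponential.
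\end{proof}

\begin{example}[Sturmian maps]\label{ex:sturmian}
Let $f$ be a long-branched Sturmian $S$-unimodal map in the sense of \cite{OV}, of any critical order. Let $[a_1,a_2,\dots]$ be its angle, and let $q_n$ be the denominators of the convergents. Then $f$ has an acip if and only if
\[ \sum_na_{2n+1}\,q_{2n}\,|c_{q_{2n}}-c|<\infty. \]

Necessity is \cite[Proposition~5.4]{OV}. For sufficiency, consider a deep cascade with $L\ge2$. It is low, so the closest return time $p$ is a co-cutting time \cite{Br95b}. The kneading sequence agrees with its shift by $p$ in the first $(L-1)p$ symbols. So the next co-cutting time exceeds $Lp\ge2p$. By the list of co-cutting times in \cite[Theorem~3.8]{OV}, this forces $p=q_{2n}$ for some $n$, and the next co-cutting time is $q_{2n}+q_{2n+1}$. Therefore $Lp\le2q_{2n+1}\le4a_{2n+1}q_{2n}$, and Theorem~\ref{thm:long} applies.
\end{example}

\begin{thebibliography}{BKNS96}

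\bibitem[AM05]{AM} A.~Avila and C.~G. Moreira, \emph{Statistical properties of unimodal maps: the quadratic family}, Ann. of Math. \textbf{161} (2005), 831--881.

\bibitem[Bl\'e04]{Ble} G.~Bl\'e, \emph{External arguments and invariant measures for the quadratic family}, Discrete Contin. Dyn. Syst. \textbf{11} (2004), 241--260.

\bibitem[BL91]{BL} A.~Blokh and M.~Lyubich, \emph{Measurable dynamics of $S$-unimodal maps of the interval}, Ann. Sci. \'Ecole Norm. Sup. \textbf{24} (1991), 545--573.

\bibitem[Bru94]{Br94} H.~Bruin, \emph{Topological conditions for the existence of invariant measures for unimodal maps}, Ergodic Theory Dynam. Systems \textbf{14} (1994), 433--451.

\bibitem[Bru95a]{Br95a} H.~Bruin, \emph{Induced maps, Markov extensions and invariant measures in one-dimensional dynamics}, Comm. Math. Phys. \textbf{168} (1995), 571--580.

\bibitem[Bru95b]{Br95b} H.~Bruin, \emph{Combinatorics of the kneading map}, Internat. J. Bifur. Chaos \textbf{5} (1995), 1339--1349.

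\bibitem[Bru98]{Br98} H.~Bruin, \emph{The existence of absolutely continuous invariant measures is not a topological invariant for unimodal maps}, Ergodic Theory Dynam. Systems \textbf{18} (1998), 555--565.

\bibitem[BKNS96]{BKNS} H.~Bruin, G.~Keller, T.~Nowicki, and S.~van Strien, \emph{Wild Cantor attractors exist}, Ann. of Math. \textbf{143} (1996), 97--130.

\bibitem[BRSS08]{BRSS} H.~Bruin, J.~Rivera-Letelier, W.~Shen, and S.~van Strien, \emph{Large derivatives, backward contraction and invariant densities for interval maps}, Invent. Math. \textbf{172} (2008), 509--533.

\bibitem[BSS03]{BSS} H.~Bruin, W.~Shen, and S.~van Strien, \emph{Invariant measures exist without a growth condition}, Comm. Math. Phys. \textbf{241} (2003), 287--306.

\bibitem[CE83]{CE} P.~Collet and J.-P. Eckmann, \emph{Positive Liapunov exponents and absolute continuity for maps of the interval}, Ergodic Theory Dynam. Systems \textbf{3} (1983), 13--46.

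\bibitem[DPU96]{DPU} M.~Denker, F.~Przytycki, and M.~Urba\'nski, \emph{On the transfer operator for rational functions on the Riemann sphere}, Ergodic Theory Dynam. Systems \textbf{16} (1996), 255--266.

\bibitem[Dob14]{Do} N.~Dobbs, \emph{On cusps and flat tops}, Ann. Inst. Fourier \textbf{64} (2014), 571--605.

\bibitem[HK90]{HK} F.~Hofbauer and G.~Keller, \emph{Quadratic maps without asymptotic measure}, Comm. Math. Phys. \textbf{127} (1990), 319--337.

\bibitem[Jak81]{Ja} M.~Jakobson, \emph{Absolutely continuous invariant measures for one-parameter families of one-dimensional maps}, Comm. Math. Phys. \textbf{81} (1981), 39--88.

\bibitem[Joh87]{Jo} S.~Johnson, \emph{Singular measures without restrictive intervals}, Comm. Math. Phys. \textbf{110} (1987), 185--190.

\bibitem[Kel90]{Ke} G.~Keller, \emph{Exponents, attractors and Hopf decompositions for interval maps}, Ergodic Theory Dynam. Systems \textbf{10} (1990), 717--744.

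\bibitem[Led81]{Le} F.~Ledrappier, \emph{Some properties of absolutely continuous invariant measures on an interval}, Ergodic Theory Dynam. Systems \textbf{1} (1981), 77--93.

\bibitem[Lyu94]{Ly94} M.~Lyubich, \emph{Combinatorics, geometry and attractors of quasi-quadratic maps}, Ann. of Math. \textbf{140} (1994), 347--404.

\bibitem[Lyu02]{Ly02} M.~Lyubich, \emph{Almost every real quadratic map is either regular or stochastic}, Ann. of Math. \textbf{156} (2002), 1--78.

\bibitem[MN00]{MN} M.~Martens and T.~Nowicki, \emph{Invariant measures for typical quadratic maps}, Ast\'erisque \textbf{261} (2000), 239--252.

\bibitem[MS93]{MS} W.~de Melo and S.~van Strien, \emph{One-dimensional dynamics}, Springer, 1993.

\bibitem[Mis81]{Mi} M.~Misiurewicz, \emph{Absolutely continuous measures for certain maps of an interval}, Publ. Math. IH\'ES \textbf{53} (1981), 17--51.

\bibitem[NP98]{NP} T.~Nowicki and F.~Przytycki, \emph{Topological invariance of the Collet--Eckmann property for $S$-unimodal maps}, Fund. Math. \textbf{155} (1998), 33--43.

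\bibitem[NS91]{NS} T.~Nowicki and S.~van Strien, \emph{Invariant measures exist under a summability condition for unimodal maps}, Invent. Math. \textbf{105} (1991), 123--136.

\bibitem[OV26]{OV} J.~Olivares-Vinales, \emph{Absolutely continuous invariant measures and the Collet--Eckmann condition for long-branched Sturmian unimodal maps}, arXiv:2608.10655, 2026.

\bibitem[She06]{Sh} W.~Shen, \emph{Decay of geometry for unimodal maps: an elementary proof}, Ann. of Math. \textbf{163} (2006), 383--404.

\end{thebibliography}
\end{document}
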